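\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{bbm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ONE{{\mathbbm 1}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cS{\mathcal{S}}
\def\eps{\varepsilon}
\def\tN{\widetilde N}
\def\BMO{\operatorname{BMO}}
\def\Lip{\operatorname{Lip}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[The least energy of a homotopy class]
{Nonlinear spline approximation and the least energy of a homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a logarithmic factor, the least $W^{s,p}$ energy in a homotopy class
of maps between closed manifolds, for $0<s\le 1<sp$.
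It is the $sp$-th power of the least Lipschitz constant on the skeleton of dimension $\lfloor sp\rfloor$.
The target is arbitrary, except at the critical exponents, where its fundamental group is assumed finite.
The proof combines a Jackson estimate for adaptive splines with a Bernstein estimate that holds up to homotopy.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A homotopy class can be measured by the least Sobolev energy of its members, as in the calculus of variations,
or by their least Lipschitz constant, as in Gromov's quantitative homotopy theory \cite{G}.
We show that the two measurements agree up to a logarithm.

Let $M$ and $N$ be closed connected Riemannian manifolds, with $d:=\dim M$ and $N$ isometrically embedded in $\RR^\nu$.
Throughout,
\[
0<s\le 1,\qquad p<\infty,\qquad r:=sp>1,\qquad k:=\min\{\lfloor r\rfloor,d\}.
\]
The energy of a Lipschitz map $f:M\to N$ is
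\[
\cE(f):=\int_M|\nabla f|^p\ \ \text{if } s=1,\qquad
\cE(f):=\int_M\int_M\frac{|f(x)-f(y)|^p}{\dist(x,y)^{d+r}}\,dx\,dy\ \ \text{if } s<1.
\]
We fix a smooth triangulation of $M$ and write $M^k$ for its $k$-skeleton.
For a homotopy class $\alpha\in[M,N]$ we put
\begin{align*}
\cE(\alpha)&:=\inf\{\cE(f): f\in\alpha \text{ is Lipschitz}\},\\
L_k(\alpha)&:=\inf\{\Lip(g): g:M^k\to N \text{ is homotopic to } \alpha|_{M^k}\}.
\end{align*}
If $r\ge d$, then $L_k(\alpha)$ is just the least Lipschitz constant in $\alpha$.

For $s=1$, White \cite{W} proved that $\cE(\alpha)$ depends only on $\alpha|_{M^k}$,
and that it vanishes exactly when this restriction is trivial.
To our knowledge the problem of finding its size has been solved only in special cases,
such as the degree and the Hopf invariant \cite{R}.
Hardt and Rivi\`ere \cite{HR} bounded $\cE(\alpha)$ from below by rational homotopy invariants when $M=S^d$ and $p=d$.
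When $r=d$ and $\pi_1(N)$ is finite, Van Schaftingen \cite{VS} showed that only finitely many classes
have energy below a given level. His method gives doubly exponential bounds, and he asked for better control.

Our main result (Theorem~\ref{thm:main}) is the two-sided estimate
\begin{equation}\label{main}
c^{-1}\cE(\alpha)^{1/r}\le L_k(\alpha)\le c\,\cE(\alpha)^{1/r}\log^{7k}\big(2+\cE(\alpha)\big),
\qquad \alpha\in[M,N].
\end{equation}
It holds for every $N$ if $r>k$, and for every $N$ with finite fundamental group if $r=k$.
In the second case it is false without a condition on $\pi_1(N)$.
Consequently, every growth exponent defined by a Sobolev energy is determined by the corresponding Lipschitz exponent.
We do not know whether the logarithm in \eqref{main} can be removed.

Our approach comes from the work of Ivanov and Petrushev \cite{IP} on $n$-term spline approximation in $\BMO(\RR)$.
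They write the critical Besov norm as an $\ell^\tau$-sum of scale invariant local errors over a multilevel partition.
A Jackson estimate then shows that a controlled number of cells carries the function up to an error that is small in $\BMO$,
though not uniformly. A Bernstein estimate recovers smoothness from the number of cells.
This scheme suits homotopy classes, since they are stable under perturbations that are small in $\BMO$ \cite{BN}.

The Bernstein estimate that we need is of a new kind.
The Lipschitz constant of an $n$-term spline admits no bound in terms of $n$, because its cells may be arbitrarily small.
We prove that a homotopy can spread the cells almost evenly over the domain.
No information about the homotopy groups of $N$ is needed for this.

Several other ideas are borrowed.
Averaging over translates of a grid goes back to Federer and Fleming \cite{FF}.
The control of topology through the places of large oscillation is used in \cite{BBM,VS}.
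Our way of allotting volume to the branches of a tree follows the theory of circuit layout \cite{BL},
and the clusters with at most three outgoing edges in \S\ref{app:balance} are modelled on \cite{F}.

\smallskip\noindent
{\bf Outline.}
Section~\ref{sec:prelim} introduces the multilevel partitions and states three auxiliary lemmas.
Section~\ref{sec:results} contains the Jackson and Bernstein estimates and their consequences,
which are compared with earlier work in Section~\ref{sec:comparison}.
The two estimates are proved in Sections~\ref{sec:jackson} and \ref{sec:bernstein}.
The remaining proofs are in the appendix, Section~\ref{sec:appendix}.

\smallskip\noindent
{\bf Notation.}
We write $I:=[0,1]$, and $\simeq$ for homotopy.
A box is a product of intervals.
Lipschitz constants refer to length metrics.
Thus the constant of a continuous map on a finite union of polyhedra is the largest of its constants on them,
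and it does not change when the map is lifted to a covering space.
The letter $c$ denotes positive constants, not always the same, that depend only on $M$, $N$, $s$, $p$ and the fixed auxiliary choices.

\section{Preliminaries}\label{sec:prelim}

\subsection{A cubical model of the skeleton}

We embed $M$ isometrically in some $\RR^m$.
After a dilation, which affects only the constants, the nearest point projection $\Pi_M$
is smooth on the closed $4\sqrt m$-neighbourhood of $M$.
Let $Z$ be the union of the closed unit lattice cubes that meet $M$, and let $X$ be the $k$-skeleton of $Z$.
By cellular approximation there is a Lipschitz map $\iota:M^k\to X$ that is homotopic in $Z$ to the inclusion.
For $f:M\to N$ and $x\in I^m$ define
\[
f_x(y):=f(\Pi_M(x+y)),\qquad y\in X.
\]
Sliding $x$ to $0$ shows that $f_x\circ\iota\simeq f|_{M^k}$. Hence
\begin{equation}\label{transfer}
L_k(\alpha)\le c\Lip(u)\quad\text{whenever } f\in\alpha \text{ and } u\simeq f_x .
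\end{equation}

\subsection{Multilevel partitions}\label{subsec:cells}

For $J\subset\{1,\dots,m\}$ let $I^J$ be the unit cube spanned by the coordinate vectors with indices in $J$.
A \emph{cell} of level $j\ge 0$ and dimension $i$ is a set $F=y+2^{-j}I^J$ with $y\in\RR^m$ and $\#J=i$.
We always parametrize it by $I^i$ through the homothety.
Bisection of the sides gives the $2^i$ \emph{children} of $F$.
Repeating it $h$ times gives the \emph{descendants of generation $h$}, and $F$ itself is the descendant of generation $0$.
We denote by $\cS(F)$ the set of all faces of dimension less than $i$ of $F$ and of its children.
The \emph{cells of $X$} are the cubes, of all dimensions, of its successive dyadic subdivisions.

Let $\Pi_N$ be the nearest point projection onto $N$. We fix a small $\delta>0$, depending on $M$ and $N$.
It is chosen so that $\Pi_N$ is defined on all convex hulls that occur below, and so that the following holds
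for the finitely many constants $c$ concerned.
If two maps into $N$ take values in one ball of radius $c\delta$, then they are homotopic,
by projecting the linear homotopy, relative to the set where they coincide.

Given a Lipschitz map $g:X\to N$, we call a cell $F$ of $X$ \emph{big} if $\diam g(F)>\delta$, and \emph{small} otherwise.
There are finitely many big cells, and a cell that contains a big cell is big. Put
\[
k_0:=k\ \text{ if } r>k,\qquad k_0:=k-1\ \text{ if } r=k .
\]
Then $1\le k_0<r$.

\begin{defn}\label{def:size}
For cells of dimension at most $k_0$ we define the \emph{size} $a(F)$ by induction on the dimension.
If $F$ is small, then $a(F):=1$. If $F$ is big and has dimension $i$, then
\begin{equation}\label{size}
a(F):=2\Big(\sum_{F'} b(F')^i\Big)^{1/i},\qquad b(F'):=\max_{G\in\cS(F')}a(G),
\end{equation}
where $F'$ runs over the big descendants of $F$ of all generations $h\ge 0$.
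The \emph{weighted number of terms} of $g$ is
\[
n(g):=\sum_{F \text{ big},\ \dim F\le k_0}a(F)^r .
\]
The \emph{depth} $D(g)$ is the least integer $D\ge 1$ such that no cell of $X$ of dimension at most $k_0$
has a big descendant of generation $D$.
\end{defn}

Since $b\ge 1$, a big cell of dimension $i\le k_0$ satisfies
\begin{equation}\label{superadd}
a(F)\ge 2b(F),\qquad a(F)^i\ge\sum_{F'\text{ child of }F}a(F')^i .
\end{equation}

\subsection{Simply connected targets}

Let $\tN$ be a closed simply connected Riemannian manifold, and let $k\ge 2$.
Two maps $u,u':I^k\to\tN$ that agree on $\partial I^k$ form a map of a sphere, whose class we denote by
$\Delta(u,u')\in\pi_k(\tN)$.
It vanishes exactly when $u\simeq u'$ relative to the boundary, and $\Delta(u,u'')=\Delta(u,u')+\Delta(u',u'')$.
If $u$ and $u'$ differ only inside some disjoint subcubes, then $\Delta(u,u')$ is the sum of the classes given by these subcubes.
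The next lemma is standard.

\begin{lem}\label{lem:standard}
$(a)$ A $\mu$-Lipschitz loop in $\tN$, $\mu\ge 1$, extends to a $c\mu$-Lipschitz map of the disc.

$(b)$ Let $u:I^k\to\tN$ be $\Lambda_0$-Lipschitz, and let finitely many classes $\beta_j\in\pi_k(\tN)$, $j\ge 1$,
be represented by $\Lambda_j$-Lipschitz maps of $S^k$, where all $\Lambda_j\ge 1$.
Then there is a map $u^*$ with the same boundary values as $u$ such that
$\Delta(u^*,u)=\sum_{j\ge1}\beta_j$ and $\Lip(u^*)^k\le c\sum_{j\ge 0}\Lambda_j^k$.
\end{lem}

\subsection{Trees of maps}\label{subsec:trees}

For each $i\ge 1$ and $0\le\ell\le 2^i+1$ we fix $\ell$ disjoint closed cubes in the interior of $I^i$,
with sides parallel to the axes. We call them \emph{holes}, and denote by $P_\ell$ the cube $I^i$ with their interiors removed.
For $\ell=2^i$ we make the following choice.
Take the concentric cube $I'$ of side $1/2$, and shrink each of its children about its centre by the factor $1/2$.
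A map on $I^i$ \emph{contains $u$ in a hole} if its restriction to the hole is $u$ composed with the homothety onto $I^i$.

In the next two lemmas $T$ is a finite rooted tree.
A vertex $v$ has $\ell_v$ children, and these are assigned to the holes of $P_{\ell_v}$.

\begin{lem}[Packing]\label{lem:pack}
Let $T$ have height at most $D$, $D\ge1$, with $\ell_v\le 2^i+1$.
Let the numbers $a_v>0$ satisfy $a_v^i\ge\sum_w a_w^i$, where $w$ runs over the children of $v$.
Then there are $cD^2$-Lipschitz maps $\rho_v:I^i\to I^i$, equal to the identity on $\partial I^i$
and, for leaves, on all of $I^i$, with the following property.

Suppose that $u_v=\bar u_v\circ\rho_v$ for every $v$, where $\bar u_v$ is continuous,
is $\Theta a_v$-Lipschitz on $P_{\ell_v}$, and contains $u_w$ in the hole of each child $w$.
Then
\[
\Lip(u_v)\le cD^4\Theta a_v\quad\text{for every } v .
\]
\end{lem}

For a simply connected target the height of the tree does not matter.

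\begin{lem}[Balancing]\label{lem:balance}
Let $k\ge 2$ and $\ell_v\in\{0,2^k\}$.
Suppose that each $u_v:I^k\to\tN$ is continuous, is $\mu_v$-Lipschitz on $P_{\ell_v}$ with $\mu_v\ge 1$,
and contains $u_w$ in the hole of each child $w$.
Then the map at the root is homotopic, relative to $\partial I^k$, to a map with Lipschitz constant at most
\[
c\log^5(2+\#T)\Big(\sum_{v\in T}\mu_v^k\Big)^{1/k}.
\]
\end{lem}

The three lemmas are proved in \S\S\ref{app:standard}--\ref{app:balance}.

\section{The least energy of a homotopy class}\label{sec:results}

The right-hand inequality in \eqref{main} is the result of the following two estimates.

\begin{thm}\label{thm:jackson}{\bf [Jackson estimate]}
For every Lipschitz map $f:M\to N$ there is $x\in I^m$ such that
\[
D(f_x)\le c\log(2+\cE(f)),\qquad n(f_x)\le c\,\cE(f)\log^{rk}(2+\cE(f)).
\]
\end{thm}

\begin{thm}\label{thm:bernstein}{\bf [Bernstein estimate]}
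Assume that $r>k$ or that $\pi_1(N)$ is finite.
Then every Lipschitz map $g:X\to N$ is homotopic to a map $u$ with
\[
\Lip(u)\le c\,n(g)^{1/r}\big(D(g)+\log(2+n(g))\big)^{6k}.
\]
\end{thm}

The left-hand inequality follows from White's construction \cite{W}, which we recall in \S\ref{app:white}.

\begin{prop}\label{prop:white}
For every $N$ and every $\alpha\in[M,N]$ we have $\cE(\alpha)\le cL_k(\alpha)^r$.
\end{prop}

\begin{thm}\label{thm:main}
If $r>k$, or if $r=k$ and $\pi_1(N)$ is finite, then \eqref{main} holds for all $\alpha\in[M,N]$.
\end{thm}

\begin{proof}
Let $f\in\alpha$ be Lipschitz. By Theorems~\ref{thm:jackson} and \ref{thm:bernstein} and by \eqref{transfer},
\[
L_k(\alpha)\le c\,\cE(f)^{1/r}\log^{7k}(2+\cE(f)).
\]
Take the infimum over $f$ and use Proposition~\ref{prop:white}.
\end{proof}

Thus, up to logarithms, $\cE(\alpha)^{1/r}$ depends on $(s,p)$ only through $r$, and it changes only when $r$ passes an integer not exceeding $d$.
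We record two consequences for $r\ge d$.
Let $\gamma_{\cE}(t)$ be the number of classes with $\cE(\alpha)\le t$.
Let $\gamma_L(t)$ be the number of classes with $L_d(\alpha)\le t$, which is finite by the Arzel\`a--Ascoli theorem.

\begin{cor}\label{cor:growth}
Assume that $r>d$, or that $r=d$ and $\pi_1(N)$ is finite.

$(a)$ For all $t>0$,
\[
\gamma_L\big(c^{-1}t^{1/r}\big)\le\gamma_{\cE}(t)\le\gamma_L\big(ct^{1/r}\log^{7d}(2+t)\big).
\]

$(b)$ For every unbounded function $z:[M,N]\to\RR$,
\[
\lim_{t\to\infty}\frac{\log\inf\{\cE(\alpha):|z(\alpha)|\ge t\}}{\log\inf\{L_d(\alpha):|z(\alpha)|\ge t\}}=r .
\]
\end{cor}

Both parts follow directly from \eqref{main}. In (b) the denominator tends to infinity because $\gamma_L$ is finite.

\section{Comparison with earlier results}\label{sec:comparison}

\subsection{Estimates for general and for special targets}

When $r>k$, the classical way to bound $L_k(\alpha)$ is to apply Morrey's inequality on a generic skeleton and to mollify at a fixed scale.
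For large energies this gives $L_k(\alpha)\le c\,\cE(\alpha)^{1/(r-k)}$, with an exponent that blows up as $r\downarrow k$.
Theorem~\ref{thm:main} replaces $1/(r-k)$ by $1/r$, which Proposition~\ref{prop:white} shows to be optimal.

For simply connected targets, rational homotopy theory can be applied to each side of \eqref{main} separately.
It bounds invariants by the Lipschitz constant \cite{G}, by the conformal energy \cite{R,HR},
and by fractional energies when $s$ is close enough to $1$ \cite{SV,PS}.
Maps with matching Lipschitz constants have been constructed for particular targets, notably the scalable ones \cite{Ma,BM}.
In general, however, the Lipschitz bound predicted by Gromov is not attained \cite{BM}.
Corollary~\ref{cor:growth}(b) identifies the Sobolev growth exponent of an invariant, studied in \cite{HR}, with the Lipschitz one,
without computing either.

If $N$ is simply connected, then $\gamma_L$ grows at most polynomially \cite{G,MW}.
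By Corollary~\ref{cor:growth}(a) so does $\gamma_{\cE}$, and its exponent is that of $\gamma_L$ divided by $r$.
For Sobolev energies and such targets this answers the question from \cite{VS} mentioned in the introduction.

\subsection{The critical case and $\BMO$}

When $r=k$, the energy does not control the oscillation on $k$-cells.
There may be an arbitrarily long nested chain of big $k$-cells, all with small faces, along which the map drifts.
This is the phenomenon that separates $\BMO$ from $L^\infty$ in \cite{IP}.
Topologically the drift is a path in $N$, and it can be shortened to bounded length when $\pi_1(N)$ is finite.

Some such assumption is necessary.
For each $k\ge 2$ there is a closed manifold $N$ for which infinitely many classes in $[S^k,N]$ have uniformly bounded critical energy
\cite[Theorem~1.2 and Proposition~2.4]{VS}.
Since $\gamma_L$ is finite, $L_k$ is unbounded on these classes.

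\section{Proof of Theorem~\ref{thm:jackson}}\label{sec:jackson}

Write $E:=\cE(f)$. We may assume that $E>0$.
Let $\chi$ be a smooth function that is supported in the $4\sqrt m$-neighbourhood of $M$ and equals $1$ on the $3\sqrt m$-neighbourhood.
Let $\bar f:=\chi\cdot(f\circ\Pi_M-f_M)$, where $f_M$ is the mean of $f$.
By Poincar\'e's inequality, the $p$-th power of the $W^{s,p}(\RR^m)$ norm of $\bar f$ is at most $cE$.

We call an arbitrary cell $F\subset\RR^m$ big if $\diam\bar f(F)>\delta$, and write $\ONE$ for the indicator function of the set of big cells.
A cell $F$ of $X$ is big for $f_x$ exactly when $x+F$ is big.
For a Borel function $\psi\ge 0$ on cells put
\[
\|\psi\|_i^r:=\sum_{j\ge 0}\ \sum_{\#J=i}2^{jr}\int_{\RR^m}\psi\big(y+2^{-j}I^J\big)^r\,dy .
\]
The complex $X$ has at most $c2^{jk}\le c2^{jr}$ cells of level $j$. Therefore
\begin{equation}\label{average}
\int_{I^m}\sum_{F}\psi(x+F)^r\,dx\le c\|\psi\|_i^r ,
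\end{equation}
where the sum is over all $i$-cells of $X$.

\subsection{Counting big cells}

We claim that
\begin{equation}\label{count}
\|\ONE\|_i^r\le cE,\qquad 1\le i\le k_0 .
\end{equation}
Fix $J$ with $\#J=i$, and let $F=y+2^{-j}I^J$. Recall that $i<r$.

\smallskip
{\em Case 1: $s=1$.}
Choose $q$ with $i<q<p$.
Let $\mathcal M_J$ be the Hardy--Littlewood maximal operator in the variables with indices in $J$,
and put $w:=(\mathcal M_J|\nabla\bar f|^q)^{1/q}$.
Morrey's inequality on $F$ gives $\diam\bar f(F)\le c2^{-j}w(y)$ for almost every $y$.
Hence
\[
\sum_{j\ge 0}2^{jp}\,\ONE\big(y+2^{-j}I^J\big)\le c\,w(y)^p .
\]
Since $\mathcal M_J$ is bounded on $L^{p/q}$, integration gives \eqref{count}.

\smallskip
{\em Case 2: $s<1$.}
Choose $\sigma$ with $i/p<\sigma<s$. The fractional Morrey inequality \cite[Theorem~8.2]{DPV}, after scaling, reads
\[
(\diam\bar f(F))^p\le c2^{-j(\sigma p-i)}\int_F\int_F\frac{|\bar f(\xi)-\bar f(\xi')|^p}{|\xi-\xi'|^{i+\sigma p}}\,d\xi\,d\xi' .
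\]
Integration in $y$ gives
\[
2^{jr}\int_{\RR^m}\ONE\big(y+2^{-j}I^J\big)dy
\le c2^{j(s-\sigma)p}\int_{h\in\RR^J,\ |h|\le\sqrt i\,2^{-j}}\frac{\|\bar f(\cdot+h)-\bar f\|_p^p}{|h|^{i+\sigma p}}\,dh .
\]
We sum the geometric series in $j$ under the integral sign. The result is at most
\[
c\int_{\RR^J}\frac{\|\bar f(\cdot+h)-\bar f\|_p^p}{|h|^{i+sp}}\,dh
\le c\int_0^\infty\Big(t^{-s}\sup_{|h|\le t}\|\bar f(\cdot+h)-\bar f\|_p\Big)^p\frac{dt}{t}\le cE,
\]
because $W^{s,p}=B^s_{pp}$. This proves \eqref{count}.

\subsection{The depth}

Let $D\ge 1$ and $1\le i\le k_0$.
The $i$-cells of $X$ of level $j$ have altogether at most
\[
c2^{jk+Di}\le c2^{-D(r-k_0)}2^{(j+D)r}
\]
descendants of generation $D$.
Sum over $j$ and $i$, and argue as in \eqref{average}.
By \eqref{count}, the number of such descendants that are big for $f_x$ has mean value at most $c2^{-D(r-k_0)}E$ over $x\in I^m$.
We can therefore fix an integer $1\le D\le c\log(2+E)$ such that
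\begin{equation}\label{depth}
|\{x\in I^m: D(f_x)>D\}|\le 1/4 .
\end{equation}

\subsection{Completion of the proof}

Define $\tilde a$ and $\tilde b$ on all cells in $\RR^m$ of dimension at most $k_0$ as in Definition~\ref{def:size},
but keep only the generations $0\le h<D$ in \eqref{size}.
If $D(f_x)\le D$, then $\tilde a(x+F)$ is the size of $F$ for $f_x$, for every cell $F$ of $X$ of dimension at most $k_0$.

For a big cell $F$ we have $\tilde b(F)^r\le 1+\sum_{G\in\cS(F)}(\tilde a\ONE)(G)^r$.
The set $\cS(F)$ consists of a bounded number of cells, of the level of $F$ or the next one, and it is translated along with $F$.
Hence
\begin{equation}\label{rec-1}
\|\tilde b\ONE\|_i^r\le cE+c\sum_{1\le i'<i}\|\tilde a\ONE\|_{i'}^r .
\end{equation}
An $i$-cell has $2^{hi}$ descendants of generation $h$, and $r>i$. Two applications of H\"older's inequality give
\[
(\tilde a\ONE)(F)^r\le 2^rD^{r/i-1}\sum_{h=0}^{D-1}2^{h(r-i)}\sum_{F'\text{ of generation }h}(\tilde b\ONE)(F')^r .
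\]
Take $F=y+2^{-j}I^J$, multiply by $2^{jr}$ and integrate in $y$.
The $2^{hi}$ terms of the inner sum have equal integrals, and $2^{jr}2^{h(r-i)}2^{hi}=2^{(j+h)r}$.
Summation over $j$ and $J$ yields
\begin{equation}\label{rec-2}
\|\tilde a\ONE\|_i^r\le cD^{r/i}\|\tilde b\ONE\|_i^r .
\end{equation}
From \eqref{rec-1} and \eqref{rec-2} we get $\|\tilde a\ONE\|_i^r\le cD^{ri}E$ by induction on $i$.
By \eqref{average}, \eqref{depth} and Chebyshev's inequality there is $x$ with $D(f_x)\le D$ and $n(f_x)\le cD^{rk}E$.
\hfill$\square$

\section{Proof of Theorem~\ref{thm:bernstein}}\label{sec:bernstein}

Write $D:=D(g)$ and $n:=n(g)$.
To each $i$-cell $F$ of $X$ we attach continuous maps $u_F:I^i\to N$ and $H_F:I^i\times I\to N$ with these properties:

\begin{itemize}
\item[(i)] On each face $G$ of $F$, the maps $u_F$ and $H_F$ restrict to $u_G$ and $H_G$.
\item[(ii)] $H_F(\cdot,0)=u_F$ and $H_F(\cdot,1)=u_F'$.
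Here $u'_F$ is the map that equals the rescaled $u_{F'}$ on the subcube of $I^i$ corresponding to each child $F'$.
It is continuous by (i).
\item[(iii)] If $i\le k_0$, then $u_F$ and $H_F$ are $\Theta_ia(F)$-Lipschitz, where $1=\Theta_0\le\Theta_1\le\cdots$ and $\Theta_i\le cD^{6i}$.
\end{itemize}

\subsection{Small cells}

Let $\sigma_F:I^i\to\RR^\nu$ be the multilinear interpolant of $g$ at the vertices of $F$.
Let $\sigma'_F$ be the piecewise multilinear spline that interpolates $g$ at the vertices of the children of $F$.
If $F$ is small, put
\[
u_F:=\Pi_N\circ\sigma_F,\qquad H_F(\cdot,t):=\Pi_N\circ\big((1-t)\sigma_F+t\sigma'_F\big).
\]
The faces and children of a small cell are small, so (i) and (ii) hold.
Both maps are $c\delta$-Lipschitz, hence $1$-Lipschitz by the choice of $\delta$.
In particular this settles dimension $0$.

\subsection{Big cells}\label{subsec:big}

We use induction on the dimension $i$ and, for fixed $i$, pass from finer to coarser levels. Put
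\[
Y:=(I^i\times\{1\})\cup(\partial I^i\times I).
\]
We fix a Lipschitz map $\omega:I^i\to Y$ as follows.
On $I^i\setminus I'$ (see \S\ref{subsec:trees}) it is the radial parametrization of $\partial I^i\times I$, with $\omega(\xi)=(\xi,0)$ on $\partial I^i$.
On $I'$ it is the homothety onto $I^i\times\{1\}$, followed in each of the $2^i$ subcubes by the map that
dilates the concentric half onto the subcube and projects the rest radially onto its boundary.
Thus $\omega$ takes the holes of $P_{2^i}$ onto the subcubes by homotheties.
It takes $P_{2^i}$ into the union of $\partial I^i\times I$ and the boundaries of the subcubes.

Let $F$ be big. By (i) and (ii), the map $u'_F$ and the homotopies $H_G$ of the faces of $F$ form a continuous map $V_F:Y\to N$.
Define
\begin{equation}\label{def-u}
u_F:=V_F\circ\omega\circ\rho_F,
\end{equation}
where $\rho_F:I^i\to I^i$ is a $cD^2$-Lipschitz map, chosen below, that is the identity on the boundary.

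The set $Y$ is bi-Lipschitz equivalent to a cube. Hence the map on $\partial(I^i\times I)$
that equals the identity on $Y$ and $\omega\circ\rho_F$ on $I^i\times\{0\}$ extends to a $cD^2$-Lipschitz map $R_F:I^i\times I\to Y$.
Put $H_F:=V_F\circ R_F$. Then (i) and (ii) hold.

The map $V_F\circ\omega$ contains the maps $u_{F'}$ of the children in its holes.
On $P_{2^i}$ it involves only the maps $u_G$ and $H_G$ with $G\in\cS(F)$. Therefore
\begin{equation}\label{frame}
\Lip\big(V_F\circ\omega|_{P_{2^i}}\big)\le c\,\Theta_{i-1}b(F).
\end{equation}
Here $b(F):=\max_{G\in\cS(F)}a(G)$ makes sense for all $i\le k$.

It remains to choose $\rho_F$. If $i>k_0$, we take the identity.
Let $i\le k_0$. The big $i$-cells of $X$ and their children form disjoint rooted trees.
Their roots are the big $i$-cells that are not children of $i$-cells of $X$, their leaves are small, and their heights are at most $D$.
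By \eqref{superadd} we can apply Lemma~\ref{lem:pack} to each tree with the weights $a(F)$, and we take for $\rho_F$ the maps it provides.
By \eqref{frame} and \eqref{superadd},
\[
\Lip(u_F)\le cD^4\Theta_{i-1}a(F).
\]
The same bound holds for $V_F$, since the sizes of the children and faces of $F$ do not exceed $a(F)$.
Hence $\Lip(H_F)\le cD^6\Theta_{i-1}a(F)$. This proves (iii).

\smallskip

By (i), the maps $u_F$ of level $j$ form a continuous map $u^{(j)}:X\to N$.
By (i) and (ii), $u^{(j)}\simeq u^{(j+1)}$.
For large $j$ all cells of level $j$ are small, and $u^{(j)}\to g$ uniformly. Hence
\begin{equation}\label{homotopic}
u^{(0)}\simeq g .
\end{equation}

\subsection{The case $r>k$}

Here $k_0=k$. If $n>0$, then $n\ge 1$ and every cell has size at most $n^{1/r}$.
So (iii) gives $\Lip(u^{(0)})\le cD^{6k}n^{1/r}$, as required.
If $n=0$, then $u^{(0)}$ is $c\delta$-Lipschitz on the connected complex $X$. It is then homotopic to a constant.

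\subsection{The case $r=k$}

Now $k\ge 2$, and the universal cover $\tN$ of $N$ is closed.
We call a $k$-cell $Q$ \emph{rough} if $\cS(Q)$ contains a big cell. A rough cell is big.
Each big cell lies in $\cS(Q)$ for a bounded number of $k$-cells $Q$, and so
\begin{equation}\label{rough}
\#\{Q\text{ rough}\}\le\sum_{Q\text{ rough}}b(Q)^k\le cn .
\end{equation}
If $Q$ is not rough, or is a child of a cell that is not rough, then all its proper faces are small.
In that case $u_Q^\circ:=\Pi_N\circ\sigma_Q$ is defined, is $1$-Lipschitz, and agrees with $u_Q$ on $\partial I^k$.

Fix a $k$-cell $F$ of level $0$.
We shall change $u_F$ by a homotopy relative to $\partial I^k$.
Since $\rho_Q$ is the identity for $k$-cells, $u_F$ contains nested rescaled copies of the maps $u_Q$,
where $Q$ runs over the big descendants of $F$ and their children.
Lift $u_F$ to $\tN$. This lifts all these copies, and we lift each $u_Q^\circ$ so that the boundary values still agree.

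Split the rough descendants of $F$ into \emph{families}, the connected components for the parent--child relation.
Let $R(\cK)$ be the largest cell of a family $\cK$.
Let $u_\cK$ be obtained from $u_{R(\cK)}$ by replacing $u_Q$ with $u_Q^\circ$ for each child $Q$ of a member of $\cK$ that is not rough.
Then
\begin{equation}\label{delta-1}
\Delta(u_{R(\cK)},u_\cK)=\sum_Q\Delta(u_Q,u_Q^\circ),
\end{equation}
where the sum is over these children.

If $Q$ is small, then $u_Q=u_Q^\circ$. Suppose that $Q$ is big but not rough.
Replace $u_{Q'}$ with $u^\circ_{Q'}$ in all holes of $u_Q$.
The resulting map and $u_Q^\circ$ take values in one ball of radius $c\delta$, so they are homotopic relative to the boundary. Hence
\begin{equation}\label{delta-2}
\Delta(u_Q,u_Q^\circ)=\sum_{Q'\text{ child of }Q}\Delta(u_{Q'},u_{Q'}^\circ).
\end{equation}
Put $u_F^\flat:=u_\cK$ if $F$ belongs to a family $\cK$, and $u_F^\flat:=u_F^\circ$ otherwise.
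Applying \eqref{delta-1} and \eqref{delta-2} repeatedly, down to the small cells, we obtain
\begin{equation}\label{delta-3}
\Delta(u_F,u_F^\flat)=\sum_{\cK:\,R(\cK)\ne F}\Delta\big(u_\cK,u^\circ_{R(\cK)}\big).
\end{equation}

If $n=0$, there are no families. Then $u^{(0)}$ is homotopic to the $c\delta$-Lipschitz map formed by the $u_F^\circ$, and so to a constant.

Let $n\ge 1$. We apply Lemma~\ref{lem:balance} to the tree formed by a family $\cK$ and the children of its members.
By \eqref{frame} we may take $\mu_Q=c\,\Theta_{k-1}b(Q)$ for $Q\in\cK$, and $\mu_Q=1$ for the leaves.
By \eqref{rough} the tree has at most $cn$ vertices.
Thus $u_\cK$ is homotopic, relative to the boundary, to a map with Lipschitz constant at most
\[
\Lambda_\cK:=cD^{6(k-1)}\log^5(2+n)\Big(\sum_{Q\in\cK}b(Q)^k\Big)^{1/k}.
\]
In particular, the term of $\cK$ in \eqref{delta-3} has a $c\Lambda_\cK$-Lipschitz representative.
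Replace $u_F^\flat$ by the improved map if $F$ is rough, and add to it the terms of \eqref{delta-3} by Lemma~\ref{lem:standard}(b).
We get a map $u_F^*$ with $\Delta(u_F^*,u_F)=0$ and, by \eqref{rough},
\[
\Lip(u_F^*)^k\le c\Big(1+\sum_\cK\Lambda_\cK^k\Big)\le cn\big(D^{6(k-1)}\log^5(2+n)\big)^k .
\]
Project the maps $u_F^*$ to $N$. Together they form a map on $X$ that is homotopic to $u^{(0)}$.
In view of \eqref{homotopic} the theorem is proved.
\hfill$\square$

\section{Appendix}\label{sec:appendix}

\subsection{Proof of Lemma~\ref{lem:standard}}\label{app:standard}

(a) Divide the circle into at most $c\mu$ equal arcs whose images have length at most $1$.
On $S^1\times I$ prescribe the loop at the bottom and a constant $y_0$ at the top.
On the vertical segments through the division points prescribe minimizing geodesics.
After each rectangle is rescaled to a square, its boundary map has bounded Lipschitz constant.
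Such loops form a compact family, each is null-homotopic, and uniformly close ones are joined by a homotopy with bounded Lipschitz constant.
Hence they have extensions with bounded Lipschitz constant.
Undo the rescaling and close the top with a constant disc.

(b) Precompose $u$ with a fixed Lipschitz map that is the identity on $\partial I^k$ and collapses $I'$ to a point.
Then $u$ has a constant value $y_0$ on $I'$.
Represent $\beta_j$ by a $c\Lambda_j$-Lipschitz map of $I^k$ with boundary value $y_0$.
Put $\Lambda^k:=\sum_{j\ge0}\Lambda_j^k$, and rescale this map to a cube whose side is a power of $2$ between $\Lambda_j/(4\Lambda)$ and $\Lambda_j/(2\Lambda)$.
These cubes have total volume at most $|I'|$.
Taken in decreasing order, they can be placed in $I'$ as non-overlapping dyadic subcubes of $I'$.
The resulting map is $c\Lambda$-Lipschitz.
\hfill$\square$

\subsection{Proof of Lemma~\ref{lem:pack}}\label{app:pack}

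Put $\ell_0:=2^i+1$ and $\eta:=1/(2\ell_0D)$.
Starting from the root, we assign to each vertex $v$ a box $B_v$ of volume $1$ whose longest side is at most $1/\eta$ times its shortest side.
All sides of such a box lie in $[\eta,1/\eta]$.
Let $A_v:B_v\to I^i$ be the affine bijection with positive diagonal matrix.

The root receives $I^i$. Suppose that $B_v$ is given and $v$ is not a leaf. For the children $w$ of $v$ put
\[
t_w:=\eta+(1-\ell_v\eta)\frac{a_w^i}{\sum_{w'}a_{w'}^i},\qquad\text{so that}\quad\sum_wt_w=1 .
\]
Cut $B_v$, perpendicularly to a longest side, into slabs of volumes $t_w$. If $i=1$, order them like the holes.
Shrink each slab about its centre by the factor $1-\eta$ to get a box $B'_w$, and let $B_w$ be the homothetic copy of $B_w'$ of volume $1$.
Since $t_w\ge\eta$, the ratio of the sides is again at most $1/\eta$. Moreover,
\begin{equation}\label{volume}
|B'_w|\ge(1-\eta)^i(1-\ell_0\eta)\,a_w^i/a_v^i .
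\end{equation}

We now construct $\rho_v$. It will map each box $A_v(B'_w)$ onto the hole of $w$ by an affine map with positive diagonal matrix,
and the rest of $I^i$ into $P_{\ell_v}$.
The projections of these boxes divide each coordinate interval into at most $2\ell_0+1$ intervals and gaps, all of length at least $\eta^2/2$.
In each coordinate take the increasing piecewise linear homeomorphism of $I$ that makes these lengths equal.
The product $\theta$ of these maps is $c\eta^{-2}$-Lipschitz. It takes our boxes to one of finitely many model configurations.

To correct the boundary values put
\[
\theta'(\xi):=(1-\zeta(\xi))\xi+\zeta(\xi)\theta(\xi),\qquad\zeta(\xi):=\min\{1,2\eta^{-2}\dist(\xi,\partial I^i)\}.
\]
This map is $c\eta^{-2}$-Lipschitz, equals $\theta$ on the boxes, and equals the identity on $\partial I^i$.
If $\zeta(\xi)<1$, then some coordinate of $\xi$ is within $\eta^2/2$ of $0$ or $1$.
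That coordinate of $\xi$ and of $\theta(\xi)$ lies in the same outermost gap of the model.
So $\theta'(\xi)$ is not interior to a model box.

Finally, for each model fix a bi-Lipschitz homeomorphism of $I^i$ that is the identity on the boundary
and carries the model boxes onto the holes by affine maps with positive diagonal matrices.
For $i=1$ this is trivial. For $i\ge 2$ one shrinks the boxes, moves them and expands them again by compactly supported smooth flows.
Let $\rho_v$ be $\theta'$ followed by this homeomorphism.

Let $u_v$ be as in the lemma, and put $\Lambda_v:=\Lip(u_v\circ A_v)$.
On $B'_w$ the map $u_v\circ A_v$ is $u_w\circ A_w$ composed with the homothety $B'_w\to B_w$.
Its Lipschitz constant there is $\Lambda_w|B'_w|^{-1/i}$.
On the rest of $B_v$ the constant is at most $c\eta^{-3}\Theta a_v$. By \eqref{volume},
\[
\frac{\Lambda_v}{a_v}\le\max\Big\{(1+c\eta)\max_w\frac{\Lambda_w}{a_w},\ c\eta^{-3}\Theta\Big\}.
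\]
For a leaf only the second term is present.
Since $(1+c\eta)^D\le c$, we get $\Lambda_v\le c\eta^{-3}\Theta a_v$ for all $v$.
It remains to note that $\Lip(u_v)\le\eta^{-1}\Lambda_v$.
\hfill$\square$

\subsection{Proof of Lemma~\ref{lem:balance}}\label{app:balance}

Denote by $u$ the map at the root, and put $W:=\sum_v\mu_v^k$.

\smallskip
{\em Case 1: $k=2$.}
The map $u$ has area at most $cW$.
By Lemma~\ref{lem:standard}(a), its boundary values have a $cW^{1/2}$-Lipschitz extension $u_0$.
Then $\Delta(u,u_0)$ is represented by a sphere of area at most $cW$.
The group $\pi_2(\tN)\cong H_2(\tN;\mathbb Z)$ is finitely generated, and finitely many closed $2$-forms detect it up to torsion.
Hence $\Delta(u,u_0)$ is a sum of at most $cW$ elements of a fixed finite set.
Now apply Lemma~\ref{lem:standard}(b).

\smallskip
{\em Case 2: $k\ge 3$.}
The domain $I^k$ of $u$ is a union of rescaled copies $P^v$ of the sets $P_{\ell_v}$.
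We give each $P^v$ the metric of $P_{\ell_v}$, so that $u$ is $\mu_v$-Lipschitz on it.
Add to $T$ one edge hanging from the root. The edges $e$ then correspond to the outer boundaries $S_e\cong\partial I^k$ of the pieces.
Put $\mu_e:=\mu_v$ if $S_e$ is the outer boundary of $P^v$.

\smallskip
{\em Step 1: A common base point.}
Mark the origin on $\partial I^k$, and thereby a point on each $S_e$.
In $P_{2^k}$ fix a piecewise linear tree that joins the marked points of the boundary components and has no other point on the boundary.
Let $\Gamma_v$ be its copy in $P^v$. For a leaf, let $\Gamma_v$ be the marked point.
The union $\Gamma$ of the $\Gamma_v$ is a tree.
Attach to $I^k$ the cone $C\Gamma$ over $\Gamma$. The resulting polyhedron $K$ is contractible.
Let $S_e^+$ be the union of $S_e$ and the segment from its marked point to the apex.

We extend $u$ to $K$. The apex goes to a point $y_0$, and the segments over the vertices of $\Gamma$ go to minimizing geodesics.
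The triangles over the edges of $\Gamma$ are filled by Lemma~\ref{lem:standard}(a).
The extension $u^+$ is $c\mu_v$-Lipschitz on $P^v\cup C\Gamma_v$, and $c\mu_e$-Lipschitz on $S_e^+$.
Since $K$ is contractible, every map $\Phi:I^k\to K$ that is the identity on $\partial I^k$ satisfies
\begin{equation}\label{contractible}
u^+\circ\Phi\simeq u\quad\text{relative to }\partial I^k .
\end{equation}

\smallskip
{\em Step 2: A tree of small height.}
A \emph{cluster} is a connected set $\cC$ of vertices of $T$ with at most three outgoing edges, called its \emph{ports}.
The tree $T$ itself is a cluster with one port.
From each cluster we remove a vertex $v(\cC)$, as follows.
If $\cC$ has at most two ports, we choose $v(\cC)$ so that each remaining component has at most $\#\cC/2$ vertices.
If $\cC$ has three ports, we choose the median of the three vertices at which they are attached.
Then each remaining component has at most two ports.

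In both cases the components are clusters, and there are at most $2^k+1$ of them. We call them the children of $\cC$.
Starting from $T$ we obtain a tree $T'$ of clusters.
Two consecutive steps at least halve the number of vertices, so $T'$ has height at most $D':=2\log_2\#T+2$.
Put
\[
\mu(\cC):=\mu_{v(\cC)}+\sum_{e\text{ port of }\cC}\mu_e .
\]
Each vertex is removed once, and each edge is a port of at most two clusters of a given generation. Hence
\begin{equation}\label{cluster-sum}
\sum_{\cC\in T'}\mu(\cC)^k\le cD'W .
\end{equation}

\smallskip
{\em Step 3: Maps on the perforated cubes.}
Let $U_\cC$ be the union of the sets $S_e^+$ over the ports of $\cC$.
It has the homotopy type of a wedge of at most three spheres of dimension $k-1\ge 2$.
By the Hurewicz theorem there is a piecewise linear map $\beta_\cC:\partial I^k\to U_\cC$
that represents the homology class of the oriented boundary of $\bigcup_{v\in\cC}P^v$.
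We choose these maps from a fixed finite list, according to the number of ports and their orientations.
For $\beta_T$ we take the identity.

Let $\cC$ have children $\cC_1,\dots,\cC_\ell$, and let $v=v(\cC)$. Put
\[
K_\cC:=P^v\cup C\Gamma_v\cup U_\cC .
\]
This polyhedron contains all the $U_{\cC_j}$, and it has the homotopy type of a wedge of $(k-1)$-spheres or of a point.
In $H_{k-1}(K_\cC)$ we have
\[
[\beta_\cC]-\sum_j[\beta_{\cC_j}]=[\partial P^v]=0 .
\]
Since $K_\cC$ is $(k-2)$-connected, this class is the only obstruction to the existence of a map $\varphi_\cC:P_\ell\to K_\cC$
that equals $\beta_\cC$ on $\partial I^k$ and the rescaled $\beta_{\cC_j}$ on the boundary of the $j$-th hole.
So such a map exists, and it can be taken piecewise linear.

Up to isomorphism, only finitely many polyhedra $K_\cC$ and boundary conditions occur, and they depend only on $k$.
We fix one solution for each of them. Then
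\begin{equation}\label{cluster-frame}
\Lip(u^+\circ\varphi_\cC)\le c\mu(\cC).
\end{equation}

\smallskip
{\em Step 4: Assembly.}
Apply Lemma~\ref{lem:pack} to $T'$ with the weights
\[
a_\cC:=\Big(\sum_{\cC'\in T',\ \cC'\subset\cC}\mu(\cC')^k\Big)^{1/k}.
\]
Starting from the leaves, define $\Phi_\cC:=\bar\Phi_\cC\circ\rho_\cC$,
where $\bar\Phi_\cC$ equals $\varphi_\cC$ on $P_\ell$ and contains $\Phi_{\cC_j}$ in the $j$-th hole.
These maps are continuous, because $\Phi_\cC=\beta_\cC$ on $\partial I^k$.
By \eqref{cluster-frame}, Lemma~\ref{lem:pack} and \eqref{cluster-sum},
\[
\Lip(u^+\circ\Phi_T)\le c(D')^4a_T\le c(D')^5W^{1/k}.
\]
Together with \eqref{contractible} this proves the lemma.
\hfill$\square$

\subsection{Proof of Proposition~\ref{prop:white}}\label{app:white}

We first note that every Lipschitz map $f:M\to N$ satisfies
\begin{equation}\label{GN}
\cE(f)\le c\int_M|\nabla f|^r .
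\end{equation}
Only the case $s<1$ needs an argument. Let $w$ be the maximal function of $|\nabla f|$. Then
\[
|f(x)-f(y)|\le c\min\{1,\dist(x,y)(w(x)+w(y))\}.
\]
Since $0<r<p$,
\[
\int_M\min\{1,\dist(x,y)w(x)\}^p\dist(x,y)^{-d-r}\,dy\le c\,w(x)^r .
\]
Now \eqref{GN} follows by symmetry and the maximal theorem in $L^r$.
This proves the proposition when $k=d$.

Let $k<d$, so that $r<k+1$. Let $g:M^k\to N$ be a Lipschitz map homotopic to $\alpha|_{M^k}$.
By the homotopy extension property and approximation, $g$ extends to a Lipschitz map $f\in\alpha$.

In a simplex of the barycentric subdivision of $M$ write $x=tz+(1-t)y$.
Here $z\in M^k$ is a convex combination of the barycentres of simplices of dimension at most $k$,
and $y$ is a convex combination of the other vertices.
For $0<\eps<1/2$ put
\[
\Psi_\eps(x):=t'z+(1-t')y,\qquad t':=\min\{1,t/\eps\}.
\]
The map $\Psi_\eps$ is homotopic to the identity, takes $\{t\ge\eps\}$ into $M^k$, and satisfies $|\nabla\Psi_\eps|\le c/\max\{t,\eps\}$.
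The set $\{t<\tau\}$ has measure at most $c\tau^{k+1}$. Hence
\[
\int_M|\nabla(f\circ\Psi_\eps)|^r\le c\Lip(g)^r+c\Lip(f)^r\eps^{k+1-r}.
\]
Use \eqref{GN}, let $\eps\to 0$, and take the infimum over $g$.
\hfill$\square$

\end{document}
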